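\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}

\title[Orders on negatively curved groups]{Invariant Orders on Negatively Curved Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a group acts on a $\delta$-hyperbolic space and that every non-trivial element moves every point by at least $1000\delta$. We show that every non-trivial element has stable commutator length at least $1/2$, and is positive for a bi-invariant partial order obtained from a quasimorphism. In particular, the group has no generalized torsion. It follows that the conjecture of Motegi and Teragaito on bi-orderability of $3$-manifold groups fails for closed hyperbolic $3$-manifolds. We also obtain hyperbolic groups without generalized torsion which have property (T), and others which are not left-orderable.
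\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed hyperbolic $3$-manifold and let $G$ be its fundamental group. One may ask in three different senses whether $G$ has enough bi-invariant orders.

The first question is whether $G$ is \emph{bi-orderable}, that is, whether it carries a bi-invariant total order. A non-trivial finitely generated group with such an order maps onto $\Z$ (see \cite{ClayRolfsen}). The answer is therefore negative whenever $M$ is a rational homology sphere.

The second question is whether each $g\neq e$ is positive for some bi-invariant \emph{partial} order, which may depend on $g$. Such an order exists unless a non-empty product of conjugates of $g$ is trivial, in which case $g$ is called a \emph{generalized torsion element}. Bi-orderable groups have no generalized torsion, and Motegi and Teragaito \cite{MT} conjectured that the converse holds for fundamental groups of $3$-manifolds. They proved this for all geometric $3$-manifolds which are not hyperbolic, and it has been confirmed for several infinite families of hyperbolic ones \cite{MT,IMT2}. Cai and Clay \cite{CaiClay} recently found a counterexample by means of a criterion for amalgamated products. Their manifold splits along an incompressible torus, and to our knowledge the hyperbolic case has remained open. In that case the conjecture predicts that every hyperbolic rational homology sphere has generalized torsion in its fundamental group.

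The third question is whether these partial orders can be taken from homogeneous quasimorphisms $f:G\to\R$. If $D(f)$ denotes the defect, then the elements with $f(a)>D(f)$ form the positive cone of a bi-invariant order. This cone is too small for our purpose, because it never contains a commutator. Ben Simon and Hartnick \cite{BSH} showed that $f$ determines a canonical \emph{maximal} order, whose dominant elements form the larger cone
\[
G^{++}_f:=\{a\in G\mid f(a)>0,\ \ f(ah)\geq f(h)\text{ for all }h\in G\}.
\]
This cone also contains the elements with $f(a)=D(f)>0$. We show that the gain is exactly what is needed, provided that $M$ has no short loops.

\begin{theorem}\label{Main3}
Let $M$ be a closed hyperbolic $3$-manifold of injectivity radius at least $500$. Then every non-trivial element of $G=\pi_1(M)$ lies in $G^{++}_f$ for some homogeneous quasimorphism $f$, and $G$ has no generalized torsion.

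Consequently, there are infinitely many closed hyperbolic $3$-manifolds whose fundamental groups have no generalized torsion and are not bi-orderable.
\end{theorem}

The examples are the rational homology spheres of large injectivity radius due to Calegari--Dunfield \cite{CD} and Boston--Ellenberg \cite{BE}. The theorem will be proved in Section \ref{Sec3mfd}.

The first part of Theorem \ref{Main3} uses neither the dimension nor the constancy of the curvature. The general statement is as follows; our convention for $\delta$-hyperbolicity is fixed in Section \ref{SecChains}.

\begin{theorem}\label{MainGeneral}
Let a group $G$ act by isometries on a $\delta$-hyperbolic geodesic space $X$, where $\delta>0$. Assume that $d(x,hx)\geq1000\delta$ for all $x\in X$ and all $h\neq e$. Then the following hold for every $g\neq e$:
\begin{itemize}
\item[(i)] If a product of conjugates of $g^{n_1},\dots,g^{n_r}$, with $r\geq1$ and all $n_i\geq1$, is a product of $m\geq0$ commutators, then
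\[
n_1+\dots+n_r\leq 2m+r-2.
\]
In particular $\scl(g)\geq 1/2$.
\item[(ii)] There is a homogeneous quasimorphism $f$ on $G$ with $f(g)=1$ and $D(f)\leq1$.
\item[(iii)] The element $g$ lies in $G_f^{++}$. It is thus positive, and even dominant, for a bi-invariant partial order, and it is not a generalized torsion element.
\end{itemize}
\end{theorem}

The bound $1/2$ is optimal for every non-abelian $G$, since commutators have stable commutator length at most $1/2$. No smaller bound would exclude generalized torsion by this route: what Ito, Motegi and Teragaito \cite{IMT1} observed is that generalized torsion elements satisfy $\scl<1/2$.

The sharp bound was proved for free groups by Duncan and Howie \cite{DH}, and for free products of torsion-free groups by Chen \cite{Chen} and by Ivanov and Klyachko \cite{IK}. It is also known for right-angled Artin groups \cite{Heuer,Marchand} and for various graphs of groups \cite{Heuer,ChenHeuer}. All these results start from a tree or a cube complex. Together with Agol's theorem \cite{Agol} they give the bound $1/2$ in some finite cover of any closed hyperbolic $3$-manifold. But the groups so obtained embed into right-angled Artin groups and are bi-orderable, so they are of no use for Theorem \ref{Main3}. From negative curvature alone, Calegari \cite{Length} and Calegari--Fujiwara \cite{CF} obtained a positive gap, and the lower bound $1/12$ for the first accumulation point of the values of $\scl$. Large displacement was used earlier by Delzant \cite{Delzant} and Bowditch \cite{Bowditch} to prove the unique product property.

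Our proof of (i) is a coarse version of the counting arguments on surfaces used for free products in \cite{DH,Chen,IK}. We attach to a surface a winding number which is an \emph{integer}, and this allows us to absorb the errors of coarse geometry without loss in the constant. The geometric input consists of a variant of Ol'shanskii's lemma on hyperbolic polygons \cite{Ol93} and of shortest cut systems, which he used in \cite{Ol89}. We prove what we need of both.

Theorem \ref{MainGeneral} also applies to groups which are far from splitting or being orderable.

\begin{theorem}\label{MainExamples}
\leavevmode
\begin{itemize}
\item[(i)] Every residually finite hyperbolic group has a subgroup of finite index which satisfies the conclusions of Theorem \ref{MainGeneral}.
\item[(ii)] There is an infinite hyperbolic group with property {\rm(T)} which satisfies these conclusions.
\item[(iii)] There is a hyperbolic group which satisfies these conclusions and is not left-orderable.
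\end{itemize}
\end{theorem}

The first group without generalized torsion which is not left-orderable was constructed in \cite{CaiClay}. We know of no earlier example as in (ii). We have not tried to optimize the constant $1000$, but some hypothesis is necessary in view of the examples in \cite{MT}. Our method does not apply to knot groups, and we do not decide the conjecture of Motegi and Teragaito for them.

Section \ref{SecOrders} explains how orders are obtained from estimates on commutator length, and treats free groups as a model case. Section \ref{SecSurfaces} contains the main estimate and the proof of Theorem \ref{MainGeneral}. In Section \ref{SecTotal} we compare the resulting partial orders with total orders and prove Theorems \ref{Main3} and \ref{MainExamples}.

\section{Quasimorphisms and their dominant sets}\label{SecOrders}

\subsection{The order defined by a quasimorphism}

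All groups are discrete. A function $f:G\to\R$ is a \emph{homogeneous quasimorphism} if $f(a^n)=nf(a)$ for all $a\in G$ and $n\in\Z$, and if its \emph{defect}
\[
D(f):=\sup_{a,b\in G}|f(ab)-f(a)-f(b)|
\]
is finite. Such a function is invariant under conjugation, and hence $|f([a,b])|\leq D(f)$; see \cite{scl}.

A conjugation-invariant subsemigroup $S\subset G$ with $e\notin S$ defines a bi-invariant partial order, in which $a>b$ means $ab^{-1}\in S$. Following \cite{EP}, we call $a>e$ \emph{dominant} if for every $h\in G$ there is $n\geq1$ with $a^n\geq h$. The set $G^{++}_f$ of the introduction is the maximal dominant set of \cite[Section 2]{BSH}. We repeat the short argument for the properties that we use.

\begin{proposition}[Ben Simon--Hartnick]\label{Dominants}
Let $f$ be a homogeneous quasimorphism on $G$. Then $G_f^{++}$ is a conjugation-invariant semigroup which does not contain $e$. It contains every $a$ with $f(a)>0$ and $f(a)\geq D(f)$. All its elements are dominant for the order that it defines.
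\end{proposition}

\begin{proof}
For $a,b\in G_f^{++}$ and $h\in G$ we have $f(abh)\geq f(bh)\geq f(h)$ and $f(ab)\geq f(b)>0$. Thus $G_f^{++}$ is a semigroup. It is invariant under conjugation because $f$ is, and it does not contain $e$ because $f(e)=0$. If $f(a)\geq D(f)$, then
\[
f(ah)\geq f(a)+f(h)-D(f)\geq f(h)\qquad(h\in G),
\]
which gives the second assertion. Finally, for $a\in G_f^{++}$ and $h\in G$ we have $f(a^nh^{-1})\geq nf(a)-f(h)-D(f)$. For large $n$ this exceeds $D(f)$, so $a^n>h$.
\end{proof}

\subsection{A criterion for dominance}

For $a\in[G,G]$ let $\cl(a)$ be the least number of commutators with product $a$, and let $\scl(a)=\lim_n \cl(a^n)/n$. If $g^n\in[G,G]$ for some $n\geq1$, one puts $\scl(g)=\scl(g^n)/n$; otherwise $\scl(g)=\infty$. We use Bavard's duality theorem \cite{Bavard} in the following form \cite[Thm.~2.70 and Prop.~2.88]{scl}: if $a\in[G,G]$ and $\scl(a)>0$, then there is a homogeneous quasimorphism $f$ with $D(f)>0$ and $f(a)=2D(f)\scl(a)$.

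\begin{proposition}\label{Criterion}
If $\scl(g)\geq1/2$, then there is a homogeneous quasimorphism $f$ with $f(g)=1$ and $D(f)\leq1$. For this $f$ we have $g\in G_f^{++}$.
\end{proposition}

\begin{proof}
If $g$ has infinite order in the abelianization of $G$, we can take for $f$ a homomorphism to $\Q$. Otherwise $g^n\in[G,G]$ for some $n\geq1$, and $\scl(g^n)\geq n/2$. Duality gives $f$ with $nf(g)\geq nD(f)>0$, and we rescale $f$. The last assertion follows from Proposition \ref{Dominants}.
\end{proof}

\subsection{A first example: free groups}\label{SecFree}

For free groups the quasimorphism can be taken to be a translation number. We recall this well-known construction as motivation; it is not used later.

Let $g=x_0\cdots x_{\ell-1}$ be a cyclically reduced word, and extend the indices periodically to $\Z$. For a generator $a$, put $i\cdot a=i+1$ if $x_i=a$, and $(i+1)\cdot a=i$ if $x_i=a^{-1}$. Since no letter is adjacent to its inverse, this is a well-defined strictly increasing partial map of $\Z$. It extends to a homeomorphism of $\R$ commuting with translation by $\ell$. We obtain a right action of the free group on $\R$ with $0\cdot g=\ell$. The translation number $f(h)=\lim_n (0\cdot h^n)/(n\ell)$ has defect at most $1$, and $f(g)=1$.

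The circle $\R/\ell\Z$ on which the group acts here is the closed geodesic representing $g$. In the setting of Theorem \ref{MainGeneral} we do not construct an action on this circle. We can, however, still count how often the boundary of a surface winds around it, and this will be enough.

\section{Surfaces and axes in hyperbolic spaces}\label{SecSurfaces}

The aim of this section is the following local form of Theorem \ref{MainGeneral}(i), in which large displacement is required only along an axis of $g$.

\begin{theorem}\label{Local}
Let $G$ act by isometries on a $\delta$-hyperbolic geodesic space $X$, where $\delta>0$, and let $g\neq e$. Let $\sigma$ be a geodesic from a point $x_0$ to $gx_0$, and assume:
\begin{itemize}
\item[(H1)] $d(x_0,gx_0)\leq d(x,gx)+\delta$ for all $x\in X$.
\item[(H2)] $d(x,hx)\geq1000\delta$ for all $x\in\sigma$ and all $h\neq e$.
\end{itemize}
If a product of conjugates of $g^{n_1},\dots,g^{n_r}$, with $r\geq1$ and all $n_i\geq1$, is a product of $m\geq 0$ commutators, then $n_1+\dots+n_r\leq2m+r-2$.
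\end{theorem}

After rescaling the metric we may and will assume that $\delta=1$.

\subsection{Chains of geodesic segments}\label{SecChains}

Write $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$. A geodesic space is \emph{$\delta$-hyperbolic} if, for any two geodesics $[x,y]$ and $[x,z]$ and any $t\leq(y|z)_x$, the points at distance $t$ from $x$ on these geodesics are at most $\delta$ apart. For $\delta=1$ this implies
\begin{equation}\label{Gromov}
(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-1 .
\end{equation}
Indeed, if $t$ is the minimum on the right, then the points at distance $t$ from $w$ on $[w,x]$ and $[w,z]$ are at most $2$ apart. We first recall a standard consequence.

\begin{lemma}\label{LocalGlobal}
Let $x_0,\dots,x_m$, $m\geq1$, be points with $d(x_i,x_{i+1})>6$ for $0\leq i<m$ and $(x_{i-1}|x_{i+1})_{x_i}\leq2$ for $0<i<m$. Then $x_m\neq x_0$.
\end{lemma}

\begin{proof}
We show by induction that $(x_0|x_{i+1})_{x_i}\leq3$. This is clear for $i=0$. If it holds for $i-1$, then
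\[
(x_0|x_{i-1})_{x_i}=d(x_{i-1},x_i)-(x_0|x_i)_{x_{i-1}}>3 .
\]
Since $(x_{i-1}|x_{i+1})_{x_i}\leq2$, the claim for $i$ follows from \eqref{Gromov}. It gives $d(x_0,x_{i+1})\geq d(x_0,x_i)+d(x_i,x_{i+1})-6>d(x_0,x_i)$.
\end{proof}

A \emph{chain} is a cyclic sequence of $N\geq1$ oriented, possibly degenerate, geodesic segments $\sigma_i=[a_i,b_i]$, some of which are \emph{marked}. Its \emph{gaps} are the numbers $\gamma_i=d(b_i,a_{i+1})$, and its \emph{marked length} $\Lambda$ is the total length of the marked segments. We call the chain \emph{separated} if $d(\sigma_i,\sigma_j)\geq7$ whenever $i\neq j$ and $\sigma_i$ is marked. The next lemma is modelled on \cite{Ol93}. Note that it places no restriction on the lengths of the unmarked segments.

\begin{lemma}\label{Chains}
Every separated chain satisfies $\Lambda\leq32N+2\sum_i\gamma_i$.
\end{lemma}

\begin{proof}
Put $\Phi:=\Lambda-2\sum_i\max\{\gamma_i,7\}$. It suffices to prove that $\Phi\leq18N$. For $N=1$ we have $\Lambda\leq\gamma_1$, so there is nothing to show. Consider a counterexample with minimal $N\geq2$. Replacing the $\sigma_i$ by subsegments preserves separation, and the chains obtained in this way form a compact family. We pass to a member of the family which maximizes $\Phi$ and, subject to this, has the least total length $\sum_i|\sigma_i|$. It is still a counterexample. We establish three properties.

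\emph{Every segment has length greater than $6$.} Deleting $\sigma_i$ replaces two gaps by a single gap of size at most $\gamma_{i-1}+|\sigma_i|+\gamma_i$. Hence it lowers $\Phi$ by at most $3|\sigma_i|$. By minimality of $N$ we get $18N-3|\sigma_i|<18(N-1)$.

\emph{Every gap is at least $7$.} If $\gamma_i<7$, then $\sigma_i$ is unmarked by separation. We could then shorten $\sigma_i$ slightly at $b_i$ without changing $\Phi$, contrary to the choice of the chain.

\emph{We have $(a_i|a_{i+1})_{b_i}\leq2$ and $(b_{i-1}|b_i)_{a_i}\leq2$.} By symmetry we treat only the first inequality. Suppose that $t:=(a_i|a_{i+1})_{b_i}>2$, and shorten $\sigma_i$ by $t$ at the end $b_i$. By hyperbolicity the new gap is at most $\gamma_i-t+1$. If $\sigma_i$ is unmarked, then $\Phi$ does not decrease while the total length does. If $\sigma_i$ is marked, then the new gap is still at least $7$, and $\Phi$ increases by at least $2(t-1)-t>0$. Both cases contradict the choice of the chain.

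The sequence $a_1,b_1,a_2,\dots,a_N,b_N,a_1$ now violates Lemma \ref{LocalGlobal}.
\end{proof}

\subsection{Framed surfaces and their winding numbers}

Let $g$ and $\sigma$ be as in Theorem \ref{Local}, and put $\ell:=d(x_0,gx_0)$. By (H2) we have $\ell\geq1000$. Define a $1$-Lipschitz path $A:\R\to X$ by letting $A|_{[0,\ell]}$ parametrize $\sigma$ by arc length and requiring $A(t+\ell)=gA(t)$. For $s\leq t\leq s+\ell$, assumption (H1) gives
\[
\ell-1\leq d(A(s),A(s+\ell))\leq d(A(s),A(t))+s+\ell-t .
\]
Therefore
\begin{equation}\label{Straight}
d(A(s),A(t))\geq|s-t|-1\qquad\text{if }|s-t|\leq\ell .
\end{equation}
Conjugating (H2) by powers of $g$, we also get
\begin{equation}\label{Thick}
d(A(s),hA(s))\geq1000\qquad(s\in\R,\ h\neq e).
\end{equation}

Let $L$ be the quotient of $G\times\R$ by the relation $(hg,t)\sim(h,t+\ell)$, with $G$ acting on the left. This is a principal $G$-bundle with holonomy $g$ over the circle $C:=\R/\ell\Z$. The map
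\[
u:L\to X,\qquad [h,t]\mapsto hA(t),
\]
is well-defined and equivariant.

Let $P$ be a compact connected oriented surface with non-empty boundary. Suppose that we are given:
\begin{itemize}
\item a principal $G$-bundle $E\to P$;
\item a finite disjoint union $I\subset\partial P$ of circles and non-degenerate closed arcs which meets every component of $\partial P$;
\item a continuous equivariant map $\varphi:E|_I\to L$ which covers a locally injective, orientation-preserving map $\tau:I\to C$.
\end{itemize}
We measure lengths in $I$ by means of $\tau$, and write $\Lambda(P)>0$ for the total length of $I$. Given a path in $P$ with both endpoints in $I$, we lift it to $E$ and apply $u\circ\varphi$ to the endpoints of the lift. The distance between the two resulting points of $X$ does not depend on the lift, and we call it the \emph{span} of the path. The closures of the components of $\partial P\setminus I$ are called \emph{bridges}.

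\begin{definition}
The surface $P$ with these data is a \emph{framed surface} if every bridge has span at most $7$, and the values of $\tau$ at its two endpoints are at distance at least $900$ in $C$.
\end{definition}

If a bridge $\beta$ runs from $p$ to $q$ in the boundary orientation, let $j(\beta)\in(0,\ell)$ be the number with $\tau(q)=\tau(p)-j(\beta)$. Thus $j(\beta)\geq900$. The \emph{winding number} of a framed surface is
\[
W(P):=\frac1\ell\Big(\Lambda(P)-\sum_\beta j(\beta)\Big).
\]
This is an integer. It is the degree of the map $\partial P\to C$ which agrees with $\tau$ on $I$ and runs backwards through the distance $j(\beta)$ along each bridge $\beta$.

\subsection{An inequality of Milnor--Wood type}

Theorem \ref{Local} concerns surfaces without bridges. We allow bridges in order to be able to argue by induction.

\begin{proposition}\label{MW}
Every framed surface satisfies $W(P)\leq-\chi(P)$.
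\end{proposition}

We first show that a counterexample has so much boundary that it can be cut along an arc of small span.

\begin{lemma}\label{ShortArc}
Let $P$ be a framed surface with $W(P)>-\chi(P)$. Then there is a properly embedded arc in $P$ of span less than $7$ whose endpoints are the midpoints of two intervals in $I$ of length $18$ with disjoint interiors.
\end{lemma}

\begin{proof}
Let $b:=1-\chi(P)\geq0$, let $k$ be the number of bridges, and let $\Lambda:=\Lambda(P)$. As $W(P)$ is an integer, we have $W(P)\geq b$. Hence
\begin{equation}\label{Long}
\Lambda\geq\ell b+900k\geq900(b+k).
\end{equation}

By a \emph{cut system} we mean a family of $b$ disjoint properly embedded arcs, with endpoints in the interior of $I$, which cut $P$ into a disc. Cut systems exist because $I$ contains an interval in each boundary component. Choose one whose total span exceeds the infimum over all cut systems by less than $1$, and let $\Delta$ be the resulting disc. The pullback of $E$ to $\Delta$ has a section. Composing it with $u\circ\varphi$ gives a map $v$ to $X$, defined on the part of $\partial\Delta$ which lies over $I$. The span of a path in $\Delta$ with endpoints in this part is the distance between the images of its endpoints under $v$.

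The circle $\partial\Delta$ consists of the $k$ bridges, $2b$ copies of arcs of the cut system, and $k+2b$ arcs over $I$. (If $k=b=0$, it is a single circle in $I$.) We subdivide the part over $I$ at the points where $\tau=0$. An arc of length $\lambda$ falls into at most $\lambda/\ell+2$ pieces, and in the case of a circle there are $\Lambda/\ell$ pieces. Each piece is mapped by $v$ isometrically onto a geodesic segment, which we mark. To each copy of a cutting arc we assign an unmarked geodesic segment joining the images of its endpoints. In the cyclic order of $\partial\Delta$, these segments form a chain of marked length $\Lambda$. Its gaps have sum at most $7k$, and the number of its segments satisfies
\[
N\leq\Lambda/\ell+2k+6b .
\]

Discard all segments of length less than $18$, and shorten the others by $9$ at both ends. This lowers the marked length by at most $18N$, and raises the sum of the gaps by at most $18N$. If no segment were left, or if the new chain were separated, then by Lemma \ref{Chains}
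\[
\Lambda-18N\leq32N+2(7k+18N).
\]
Together with \eqref{Long} this would give
\[
\Lambda\leq86N+14k\leq\frac{86\Lambda}{\ell}+516(b+k)\leq\Big(\frac{86}{1000}+\frac{516}{900}\Big)\Lambda<\Lambda,
\]
which is absurd. Hence there is a point $x\in\partial\Delta$, lying in one of the pieces over $I$ at distance at least $9$ from its ends, such that $d(v(x),z)<7$ for a point $z$ on another segment of the original chain. Moreover $z$ has distance at least $9$ from both ends of that segment.

Suppose that the segment containing $z$ is unmarked. It belongs to a copy $c_1\subset\partial\Delta$ of a cutting arc $c$; let $c_2$ be the other copy. Join $x$ to an interior point of $c_1$ by a chord $\eta$ of $\Delta$. This chord divides $\Delta$ into two discs $\Delta'$ and $\Delta''$, where $c_2\subset\Delta''$, say. It also divides $c$ into two arcs $c'$ and $c''$, whose copies in $c_1$ lie in $\Delta'$ and $\Delta''$ respectively. Replace $c$ by $\eta\cup c''$. The result is again a cut system, since cutting along it yields $\Delta'$ and $\Delta''$ glued along $c'$, which is a disc. The span of $\eta\cup c''$ is the distance from $v(x)$ to one end of the segment containing $z$. It is therefore less than $7+\operatorname{span}(c)-9$. The total span has dropped by more than $2$, contrary to the choice of the cut system.

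Thus the segment is marked, and $z=v(y)$ for a point $y$ in another piece over $I$, at distance at least $9$ from the ends of that piece. A chord of $\Delta$ from $x$ to $y$ is the required arc.
\end{proof}

\begin{proof}[Proof of Proposition \ref{MW}]
Suppose that there are counterexamples, that is, framed surfaces with $W+\chi>0$. Consider those for which $b=1-\chi$ is minimal. Among them choose $P$ such that $\Lambda(P)$ exceeds the infimum by less than $1$. Let $\alpha$ be an arc as in Lemma \ref{ShortArc}, with endpoints $x$ and $y$. We construct a surface $P'$ with one or two components, each of them framed. The functions $W$, $\chi$ and $\Lambda$ are extended additively to $P'$.

\emph{Case 1: $\tau(x)$ and $\tau(y)$ are at distance at least $900$ in $C$.} Let $P'$ be obtained by cutting $P$ along $\alpha$. The two copies of $\alpha$ are new bridges, and they satisfy the conditions in the definition of a framed surface. They are traversed in opposite directions, so their values of $j$ add up to $\ell$. Hence $W(P')=W(P)-1$.

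\emph{Case 2: $\tau(x)$ and $\tau(y)$ are at distance less than $900$.} Lift $\alpha$ to $E$. We can write the images of the endpoints of the lift under $\varphi$ as $[h,s]$ and $[h',t]$, with $|s-t|<900$. Then
\[
d(hA(s),h'A(s))\leq d(hA(s),h'A(t))+|s-t|<907,
\]
so $h=h'$ by \eqref{Thick}. Now \eqref{Straight} yields $|s-t|<8$. Slide the endpoint $y$ of $\alpha$ along $I$ through the signed distance $s-t$. It stays in the interior of the interval provided by Lemma \ref{ShortArc}, and afterwards both ends of the lift of $\alpha$ have the same image in $L$.

Let $P'$ be obtained by cutting $P$ along the new arc $\alpha$ and contracting each of its two copies to a point. In $\partial P'$ the part of $I$ arriving at $x$ is followed by the part leaving $y$, and the part arriving at $y$ is followed by the part leaving $x$. The bundle $E$ descends to $P'$, and by the previous paragraph so do the maps $\tau$ and $\varphi$. The bridges are unchanged. Hence $W(P')=W(P)$.

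In both cases $\chi(P')=\chi(P)+1$ and $\Lambda(P')=\Lambda(P)$. It follows that
\[
W(P')+\chi(P')\geq W(P)+\chi(P)>0,
\]
so some component $Q$ of $P'$ is a counterexample. If $P'$ is connected, then $1-\chi(Q)=b-1$, contradicting the minimality of $b$. Otherwise the non-negative numbers $1-\chi$ of the two components add up to $b$, so $1-\chi(Q)=b$ by minimality. The two intervals of length $9$ in $I$ which are adjacent to $x$ lie in different components of $P'$. Thus $\Lambda(Q)\leq\Lambda(P)-9$, contradicting the choice of $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Local}]
Let $P$ be the oriented surface of genus $m$ with $r$ boundary components. The given equation defines a homomorphism $\pi_1(P)\to G$, and hence a principal $G$-bundle $E\to P$, whose holonomy along the $i$-th oriented boundary circle is conjugate to $g^{n_i}$. Put $I=\partial P$, and let $\tau$ be a covering of $C$ of degree $n_i$ on the $i$-th circle. Then $E|_I$ and $\tau^*L$ have conjugate holonomies on each circle, so they are isomorphic. This makes $P$ a framed surface without bridges. Proposition \ref{MW} gives
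\[
n_1+\dots+n_r=W(P)\leq-\chi(P)=2m+r-2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainGeneral}]
Since $\delta>0$, there is a point $x_0$ satisfying (H1), and (H2) holds by assumption. Theorem \ref{Local} gives the inequality in (i). For $r=1$ it says that $\cl(g^n)\geq(n+1)/2$ whenever $n\geq1$ and $g^n\in[G,G]$, so $\scl(g)\geq1/2$. Parts (ii) and (iii) follow from Propositions \ref{Criterion} and \ref{Dominants}.
\end{proof}

\begin{remark}
If $g\neq e$ is a commutator, then the quasimorphism of Theorem \ref{MainGeneral} must satisfy $f(g)=D(f)=1$. Such elements are thus positive for the order defined by $G_f^{++}$, although they never satisfy the strict inequality $f(g)>D(f)$.
\end{remark}

\section{Comparison with total orders}\label{SecTotal}

\subsection{Hyperbolic $3$-manifolds}\label{Sec3mfd}

The hyperbolic plane is $\delta$-hyperbolic in our sense with $\delta=2\log\frac{1+\sqrt5}{2}<1$, the extremal case being that of an ideal triangle. By comparison, every CAT$(-1)$ space is $1$-hyperbolic. Theorem \ref{Local} therefore has the following consequence.

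\begin{corollary}\label{Geodesics}
Let $M$ be a complete Riemannian manifold of sectional curvature at most $-1$, and let $g\in G=\pi_1(M)$ be represented by a non-constant closed geodesic along which the injectivity radius is at least $500$. Then $\scl(g)\geq1/2$, and $g\in G_f^{++}$ for some homogeneous quasimorphism $f$.
\end{corollary}

\begin{proof}
Take $x_0$ on the axis of $g$ in the universal covering, where the displacement of $g$ is minimal. The least displacement of a non-trivial deck transformation at a point is twice the injectivity radius at the image of that point. So (H1) and (H2) hold with $\delta=1$, and we conclude by Theorem \ref{Local} and Proposition \ref{Criterion}.
\end{proof}

The remaining ingredient is arithmetic. The following manifolds were constructed in \cite{CD}, where the vanishing of their first Betti numbers was deduced from conjectures in number theory. An unconditional proof was given in \cite{BE}.

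\begin{theorem}[Calegari--Dunfield, Boston--Ellenberg]\label{Tower}
There is a sequence of closed hyperbolic $3$-manifolds $M_n$ with $H_1(M_n;\Q)=0$ whose injectivity radii tend to infinity.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{Main3}]
Every non-trivial element of the fundamental group of a closed hyperbolic manifold is represented by a closed geodesic. The first part thus follows from Corollary \ref{Geodesics} and Proposition \ref{Dominants}. It applies to all but finitely many of the manifolds $M_n$ of Theorem \ref{Tower}. Their fundamental groups are finitely generated and non-trivial, and they have finite abelianization. Hence they do not map onto $\Z$ and are not bi-orderable. Since the injectivity radii are unbounded, Mostow rigidity shows that infinitely many homeomorphism types occur.
\end{proof}

\subsection{Kazhdan groups}

\begin{proof}[Proof of Theorem \ref{MainExamples}(i) and (ii)]
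Let $\Gamma$ be a residually finite hyperbolic group, and let $X$ be a Cayley graph of $\Gamma$ for a finite generating set. Then $X$ is $\delta$-hyperbolic for some $\delta>0$. As the action is proper and cocompact, the non-trivial elements which move some point of $X$ by less than $1000\delta$ form finitely many conjugacy classes. There is a normal subgroup $G$ of finite index which avoids these classes, and Theorem \ref{MainGeneral} applies to $G$. This proves (i).

For (ii), let $\Gamma$ be a cocompact lattice in $\mathrm{Sp}(n,1)$ with $n\geq2$. It is an infinite hyperbolic group, and it is residually finite because it is finitely generated and linear. Both $\Gamma$ and its subgroups of finite index have property (T), see \cite{BHV}. So (i) yields the desired group.
\end{proof}

A group with property (T) does not map onto $\Z$. In the examples just constructed, therefore, no subgroup of finite index is bi-orderable.

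\subsection{A group which is not left-orderable}

To exclude left-invariant orders we use triangular relations which no choice of signs can satisfy, an idea that appears for random groups in \cite{Orlef}. We need a theorem of Erd\H{o}s and Hajnal \cite{EH}: for every $K$ there is a finite $3$-uniform hypergraph which has no cycle with fewer than $K$ hyperedges, and in which every $2$-colouring of the vertices has a monochromatic hyperedge.

\begin{proof}[Proof of Theorem \ref{MainExamples}(iii)]
Choose an integer $q\geq7$ so large that the equilateral hyperbolic triangle $T$ with angles $2\pi/q$ has altitude at least $1000$. Copies of $T$ tile the hyperbolic plane. Choose $K\geq q$ such that every geodesic segment of length at most $1000$ meets fewer than $K$ tiles, and take a hypergraph as above for this $K$. Let $G$ have one generator for each vertex and one relator $xyz$ for each hyperedge $\{x,y,z\}$, the three vertices being ordered arbitrarily. Let $Y$ be the presentation complex, with each $2$-cell isometric to $T$.

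A \emph{closed gallery} is a cyclic sequence of triangles in $Y$ in which consecutive triangles are distinct and adjacent along a specified edge, and each triangle is entered and left through different edges. It determines a closed walk without backtracking in the incidence graph of the hypergraph. It therefore has at least $K$ terms.

Each generator occurs at most once in each relator, so every embedded loop in the link of the vertex of $Y$ determines a closed gallery. Such a loop thus has length at least $2\pi K/q\geq2\pi$. By the link condition \cite[Ch.~II.5]{BH}, the universal covering $X$ of $Y$ is CAT$(-1)$. In particular $G$ is hyperbolic, and the minimal displacement of any $h\neq e$ is the length of a closed geodesic in $Y$.

Suppose that $Y$ has a closed geodesic of length less than $1000$. It avoids the vertex, by the choice of the altitude. Hence it crosses the edges transversally and determines a closed gallery. Unfolding this gallery into the tiling, we obtain a geodesic segment of length less than $1000$ which meets at least $K$ tiles. This is impossible, so Theorem \ref{MainGeneral} applies to the action of $G$ on $X$ with $\delta=1$.

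Finally, the edges of $Y$ lift to geodesic segments in $X$, so all generators of $G$ are non-trivial. Given a left-invariant total order on $G$, colour the generators by their signs. For a monochromatic hyperedge the relator $xyz$ would be a product of three positive or of three negative elements, and could not be trivial. Thus $G$ is not left-orderable.
\end{proof}

\end{document}
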